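\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{times}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{A quartic fourfold with a decomposition of the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit a smooth complex quartic fourfold which admits an integral Chow
decomposition of the diagonal, and such quartics in every higher dimension.
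From lines and conics we construct elements of integral group rings
which annihilate the class of the generic point.
The equianharmonic binary quartic has diagonal symmetries in two different
coordinate systems, and these yield two coprime annihilators.
We also treat the Fermat hypersurfaces of prime degree $d$ and dimension at least $2d-4$.
For quartic threefolds the question remains open;
we give an example whose torsion order divides $4$.
\end{abstract}

\subjclass[2020]{14C25 (Primary) 14E08, 14J70 (Secondary)}
\keywords{Decomposition of the diagonal, zero-cycles, torsion order, quartic hypersurfaces, Fermat hypersurfaces}

\maketitle

%%%
\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ over $\C$.
Its \emph{torsion order} $\Tor(X)$ is the least positive integer $N$ such that
\begin{equation}\label{eq:dec}
N[\Delta_X]=[X]\times z+Z \quad \text{in } \CH_n(X\times X)
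\end{equation}
for a zero-cycle $z$ on $X$ and a cycle $Z$ supported on $D\times X$,
where $D\subsetneq X$ is closed (cf. \cite{BS}, \cite{CL}).
We put $\Tor(X)=\infty$ if there is no such $N$.
When $\Tor(X)=1$, one says that $X$ has an \emph{integral decomposition of the diagonal}.
Stably rational varieties have this property,
and Voisin's specialization method \cite{V1} has made it a principal tool for proving irrationality.
For a smooth hypersurface $X\subset \P^{n+1}$ of degree $d$, the following facts are known.

\begin{itemize}
\item
If $d\le n+1$, then $\Tor(X)$ divides $d!$ (Roitman \cite{Ro}; see also \cite{CL}).
\item
A very general quartic has $\Tor(X)\ne1$ for $n=3$ (Colliot-Th\'el\`ene--Pirutka \cite{CP}),
for $n=4$ (Totaro \cite{To}) and for $n=5$ (Pavic--Schreieder \cite{PS}).
So does a very general hypersurface with $n\ge3$ and $d\ge\log_2n+2$ (Schreieder \cite{Sc}).
\item
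There are smooth cubics with $\Tor(X)=1$ in every dimension $n\ge2$
(Voisin \cite{V2} for $n=3$, Colliot-Th\'el\`ene \cite{CT} in general).
\end{itemize}

The results in the second item concern very general members only.
It is natural to ask whether they hold for \emph{every} smooth quartic of the given dimension,
as this would show that none of these quartics is stably rational.
We show that the answer is negative already in dimension four.
To our knowledge, the published literature contains no smooth complex hypersurface
of degree at least four with $\Tor(X)=1$.

Consider the equianharmonic binary quartic form
\[
h(x,y)=x^3y+y^4.
\]

\begin{thm}\label{thm1}\
\begin{enumerate}
\item
The smooth quartic fourfold in $\P^5$ defined by
\[
h(x_1,y_1)+h(x_2,y_2)+h(x_3,y_3)=0
\]
has an integral decomposition of the diagonal.
\item
More generally, let $n\ge4$ and let $X\subset\P^{n+1}$ be a smooth quartic defined by
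\begin{equation}\label{eq:X}
h(x_1,y_1)+h(x_2,y_2)+x_3^3z_1+g(z_1,\dots,z_{n-3})=0,
\end{equation}
where $g$ is a quartic form. Then $\Tor(X)=1$.
\end{enumerate}
\end{thm}

The hypersurface \eqref{eq:X} is smooth for $g=z_1^4+\cdots+z_{n-3}^4$,
so that we get examples for all $n\ge4$.
Their Chow groups of zero-cycles and their unramified cohomology are trivial
over every field extension (see Corollary \ref{cor1}).
We do not know whether they are stably rational.

Our second result concerns the Fermat hypersurface $F_d^n\subset\P^{n+1}$
defined by $x_0^d+\cdots+x_{n+1}^d=0$.

\begin{thm}\label{thm2}
Let $d\ge3$.
\begin{enumerate}
\item If $n\ge d-1$, then $\Tor(F_d^n)$ divides a power of $d$.
\item If $d$ is a prime and $n\ge 2d-4$, then $\Tor(F_d^n)=1$.
\end{enumerate}
\end{thm}

For instance, the Fermat quintic sixfold has an integral decomposition of the diagonal.
For $d=3$ we recover a case of \cite{CT}.

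Smooth quartic curves and surfaces have infinite torsion order, since they carry non-zero holomorphic forms.
Thus $n=3$ is the only dimension which Theorem \ref{thm1} leaves undecided.
We have not been able to settle it, and can prove only the following.

\begin{thm}\label{thm3}
The torsion order of the smooth quartic threefold in $\P^4$ defined by
\begin{equation}\label{eq:Y}
h(x_1,y_1)+h(x_2,y_2)+z^4=0
\end{equation}
divides $4$.
\end{thm}

Let us indicate the method and its sources.
The idea of annihilating zero-cycles by norm elements of a group ring
is due to Inose--Mizukami \cite{IM}, who applied it to Bloch's conjecture for surfaces.
The use of subsets on which a character is trivial is familiar from
the inductive structure of Fermat varieties \cite{SK}.
We apply both to the generic point, with integral coefficients.
A group of diagonal automorphisms of exponent $m$ then gives information only away from $m$,
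so that a second group is needed.
For the quartic \eqref{eq:X} the two groups can be made to share the same variables:
the form $h$ is linear in $x^3$, and in other coordinates $a,b$ it is a quadratic form in $a^2,b^2$.
This is what allows us to reach dimension four.

Section \ref{s2} reformulates the torsion order in terms of the generic point.
The relations coming from lines and conics are constructed in section \ref{s3}.
We combine them in section \ref{s4} to prove Theorem \ref{thm1}.
Sections \ref{s5} and \ref{s6} contain the proofs of Theorems \ref{thm2} and \ref{thm3}.

%%%
\section{Preliminaries on zero-cycles}\label{s2}

All Chow groups have integral coefficients.
We write $\zeta_m=e^{2\pi i/m}$, and $\mu_m$ for the group it generates.

\subsection{The generic point}

Let $X$ be a smooth projective variety of dimension $n$ over $\C$, put $K=\C(X)$,
and let $\eta\in X(K)$ be the generic point.
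We call a class in $\CH_0(X_K)$ \emph{constant} if it comes from $\CH_0(X)$.
Put
\[
C(X)=\operatorname{Coker}\bigl(\CH_0(X)\to\CH_0(X_K)\bigr),
\]
and let $\delta\in C(X)$ be the class of $\eta$.
The group $\Aut(X)$ acts on $X_K$ by $K$-automorphisms and preserves the constant classes.
Hence $C(X)$ is a $\Z[\Aut(X)]$-module, and $\sigma\delta$ is the class of the point $\sigma\eta\in X(K)$.

\begin{lem}\label{lem:order}
The order of $\delta$ in $C(X)$ is $\Tor(X)$.
\end{lem}

\begin{proof}
We have $\CH_0(X_K)=\varinjlim_U\CH_n(U\times X)$, where $U$ ranges over the dense open subsets of $X$.
Under this identification, $[\Delta_X]$ gives $[\eta]$ and $[X]\times z$ gives $z_K$.
By the localization sequence, the equality $N[\eta]=z_K$ is equivalent to \eqref{eq:dec} for some $Z$.
\end{proof}

From now on, $X\subset\P^{n+1}$ is a smooth hypersurface of degree $d\ge3$ and dimension $n\ge2$,
defined by a form $F$.
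For a one-cycle $\Gamma$ on $\P^{n+1}_K$, we denote by $X\cdot\Gamma\in\CH_0(X_K)$
its intersection with the Cartier divisor $X_K$ (cf. \cite[\S 2.3]{Fu}).
Note that this is defined even if $\Gamma$ has components inside $X_K$.

\begin{lem}\label{lem:const}\
\begin{enumerate}
\item For any one-cycle $\Gamma$ on $\P^{n+1}_K$, the class $X\cdot\Gamma$ is constant.
\item If $\Lambda\subset X$ is a linear subspace defined over $\C$,
then any zero-cycle on $\Lambda_K$ is constant on $X_K$.
\end{enumerate}
\end{lem}

\begin{proof}
The class $X\cdot\Gamma$ depends only on the class of $\Gamma$ in $\CH_1(\P^{n+1}_K)$
by \cite[Corollary 2.4.1]{Fu}, and this group is generated by a line defined over $\C$.
This proves (i).
For (ii), note that $\CH_0(\Lambda_K)$ is generated by a point defined over $\C$.
\end{proof}

\subsection{Norm elements}

Let $\rho_1,\dots,\rho_m$ be the standard generators of $\mu_m^m$.
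For a non-empty subset $I\subset\{1,\dots,m\}$, put
\[
\rho_I=\prod_{i\in I}\rho_i,
\qquad
N_I=1+\rho_I+\cdots+\rho_I^{m-1}\ \in\Z[\mu_m^m].
\]

\begin{lem}\label{lem:norm}
The ideal of $\Z[\mu_m^m]$ generated by the $N_I$'s contains a power of $m$.
\end{lem}

\begin{proof}
Put $R=\Z[1/m,\zeta_m]$.
Since $R$ is faithfully flat over $\Z[1/m]$,
it suffices to show that the $N_I$'s generate the unit ideal of $R[\mu_m^m]$.
This ring is a product of copies of $R$ indexed by the characters $\chi$ of $\mu_m^m$.
For a given $\chi$, two of the $m+1$ elements
$\chi(\rho_1\cdots\rho_j)\in\mu_m$ $(0\le j\le m)$ coincide.
Hence $\chi(\rho_I)=1$ for a non-empty interval $I$, and $\chi(N_I)=m$ is a unit of $R$.
\end{proof}

For $m=2$ we shall use the more precise identity
\begin{equation}\label{eq:two}
2=(1+\sigma)-\sigma(1+\tau)+(1+\sigma\tau),
\end{equation}
which holds for any elements $\sigma,\tau$ of a group.

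%%%
\section{Relations from lines and conics}\label{s3}

We fix a vector of homogeneous coordinates for $\eta$, and denote it by the same letter.
No non-zero linear form over $\C$ vanishes at $\eta$.

\subsection{Lines through an orbit}

\begin{ppn}\label{prop:line}
Divide the coordinates into two non-empty groups $u$ and $v$.
Suppose that one of the following holds.
\begin{enumerate}
\item $F=A(u)+B(v)$, and $m=d$.
\item $F=A(u,v)+B(v)$ with $A$ of bidegree $(d-1,1)$, and $m=d-1$.
\end{enumerate}
Let $\rho\in\Aut(X)$ be given by $(u,v)\mapsto(\zeta_mu,v)$. Then we have
\[
(1+\rho+\cdots+\rho^{m-1})\delta=0.
\]
\end{ppn}

\begin{proof}
Write $\eta=(u_0,v_0)$ and let $\ell\subset\P^{n+1}_K$ be the line parametrized by $(tu_0,sv_0)$.
Since $X$ is smooth, the forms $A$ and $B$ are non-zero.
Thus $A$ is not a multiple of $F$, and $A(\eta)\ne0$.
Using $B(\eta)=-A(\eta)$, we find
\[
F(tu_0,sv_0)=A(\eta)\,s^{d-m}(t^m-s^m).
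\]
It follows that
\[
X\cdot\ell=\sum_{j=0}^{m-1}[\rho^j\eta]+(d-m)[(u_0,0)].
\]
The left hand side is constant by Lemma \ref{lem:const} (i).
The last term occurs only in the case (ii).
In that case the linear subspace $\{v=0\}$ is contained in $X$,
and this term is constant by Lemma \ref{lem:const} (ii).
\end{proof}

\subsection{Conics tangent along an orbit}

\begin{ppn}\label{prop:conic}
Let $d=4$, and divide the coordinates into three non-empty groups $u$, $v$ and $w$.
Suppose that $F$ is invariant under
\[
\sigma\colon(u,v,w)\mapsto(-u,v,w),
\qquad
\tau\colon(u,v,w)\mapsto(u,-v,w).
\]
Then we have
\[
2(1+\sigma)(1+\tau)\delta=0.
\]
\end{ppn}

\begin{proof}
Write $\eta=(u_0,v_0,w_0)$ and consider the morphisms
\begin{align*}
&\iota\colon\P^2_K\to\P^{n+1}_K;\quad [t_1:t_2:t_3]\mapsto(t_1u_0,t_2v_0,t_3w_0),\\
&\varphi\colon\P^2_K\to\P^2_K;\quad [t_1:t_2:t_3]\mapsto[t_1^2:t_2^2:t_3^2].
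\end{align*}
The first is a linear embedding, and the second is finite and flat.
The quartic form $\iota^*F$ is even in $t_1$ and in $t_2$, hence also in $t_3$.
Therefore $\iota^*F=\varphi^*q$ for a quadratic form $q$ over $K$, which vanishes at $P=[1:1:1]$.
Let $Q$ be the pseudo-divisor on $\P^2_K$ defined by the section $q$ of $\mathcal{O}(2)$.

Choose a $K$-line $\ell$ through $P$ whose direction lies in the kernel of the differential of $q$ at $P$.
Then $q|_\ell$ either has the divisor $2[P]$ or is identically zero.
In both cases we have $Q\cdot[\ell]=2[P]$ in $\CH_0(|Q|\cap\ell)$.
The fiber $\varphi^{-1}(P)$ consists of the four reduced points $[\pm1:\pm1:1]$,
which $\iota$ maps to $\eta$, $\sigma\eta$, $\tau\eta$ and $\sigma\tau\eta$.
By the projection formula and the compatibility with flat pull-back
\cite[Proposition 2.3 (c), (d)]{Fu}, we obtain
\[
X\cdot\iota_*\varphi^*[\ell]
=\iota_*\varphi^*(Q\cdot[\ell])
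=2\bigl([\eta]+[\sigma\eta]+[\tau\eta]+[\sigma\tau\eta]\bigr)
\]
in $\CH_0(X_K)$.
The left hand side is constant by Lemma \ref{lem:const} (i).
\end{proof}

\subsection{Lines meeting a linear subspace}

The following is a variant of Roitman's argument \cite{Ro} for the bound $d!$.
It will be used only in section \ref{s5}.

\begin{ppn}\label{prop:linear}
If $X$ contains a linear subspace $\Lambda$ of dimension $d-2$, then $(d-1)!\,\delta=0$.
\end{ppn}

\begin{proof}
Since $F$ vanishes at $\eta$ and on $\Lambda$, we can write
\[
F(s\eta+tw)=\sum_{j=1}^{d-1}s^{d-j}t^jF_j(w)\qquad(w\in\Lambda_K),
\]
where $F_j$ is a form of degree $j$ on $\Lambda_K\simeq\P^{d-2}_K$.
Intersecting $\Lambda_K$ with the pseudo-divisors defined by $F_1,\dots,F_{d-2}$,
we get a zero-cycle $\sum_w n_w[w]$ of degree $(d-2)!$ supported on their common zero locus.

Let $w$ be a closed point of this locus, $L$ its residue field,
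and $\ell\subset\P^{n+1}_L$ the line joining $\eta$ and $w$.
On $\ell$ the form $F$ equals $st^{d-1}F_{d-1}(w)$.
Whether or not $F_{d-1}(w)$ vanishes, this gives
\[
X\cdot\ell=(d-1)[\eta]+[w]\quad\text{in }\CH_0(X_L).
\]
Pushing forward to $X_K$ and applying Lemma \ref{lem:const}, we obtain $(d-1)[L:K]\,\delta=0$.
It remains to multiply by $n_w$ and sum over $w$.
\end{proof}

%%%
\section{Proof of Theorem \ref{thm1}}\label{s4}

The statement (i) is the case $n=4$, $g=z_1^4$ of (ii).
The fourfold is smooth because the partial derivatives $3x^2y$ and $x^3+4y^3$ of $h$
vanish simultaneously only at the origin.
Let $X$ be a smooth quartic of the form \eqref{eq:X}.
We shall annihilate $\delta$ by a power of $3$ and by a power of $2$.

\subsection{Symmetries of order three}

Let $\mu_3^3$ act on $X$, the generator $\rho_i$ multiplying $x_i$ by $\zeta_3$
and fixing the other coordinates.
Put $y_3=z_1$.
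For a non-empty subset $I\subset\{1,2,3\}$, we have
\[
F=\sum_{i\in I}x_i^3y_i+B,
\]
where $B$ does not involve any $x_i$ with $i\in I$.
Proposition \ref{prop:line} (ii), applied to $u=(x_i)_{i\in I}$, gives $N_I\delta=0$.
By Lemma \ref{lem:norm}, we conclude that
\begin{equation}\label{eq:three}
3^r\delta=0\quad\text{for some } r\ge0.
\end{equation}

\subsection{Symmetries of order two}

Introduce the coordinates
\[
a=x+(1+\sqrt3)y,\qquad b=x+(1-\sqrt3)y.
\]

\begin{lem}\label{lem:even}
The form $h$ is a quadratic form in $a^2$ and $b^2$.
\end{lem}

\begin{proof}
We have $h=q_1q_2$ with $q_1=xy+y^2$ and $q_2=x^2-xy+y^2$.
Expanding the squares, we find
\[
a^2=q_2+(3+2\sqrt3)q_1,\qquad b^2=q_2+(3-2\sqrt3)q_1.
\]
Hence $q_1$ and $q_2$ are linear combinations of $a^2$ and $b^2$.
\end{proof}

We state the next step in a form which also covers the threefold \eqref{eq:Y}.

\begin{ppn}\label{prop:eight}
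Suppose that $F=h(x_1,y_1)+h(x_2,y_2)+G$,
where $G$ is a quartic form in one or more further variables.
Then we have $8\delta=0$.
\end{ppn}

\begin{proof}
For $i=1,2$, replace $(x_i,y_i)$ by the coordinates $(a_i,b_i)$ as above.
Let $S_i$ be the set of the three involutions which change the sign of $a_i$, of $b_i$, or of both,
and fix the other coordinates.
They preserve $F$ by Lemma \ref{lem:even}.
Take $\sigma\in S_1$ and $\tau\in S_2$.
The sets of coordinates whose signs they change are non-empty and disjoint,
and do not contain the variables of $G$.
Therefore Proposition \ref{prop:conic} gives
\[
2(1+\sigma)(1+\tau)\delta=0\qquad(\sigma\in S_1,\ \tau\in S_2).
\]

Let $\mathfrak{a}_i$ be the ideal generated by $\{1+\sigma\mid\sigma\in S_i\}$
in the integral group ring of the abelian group generated by $S_1\cup S_2$.
We have shown that $2\mathfrak{a}_1\mathfrak{a}_2$ annihilates $\delta$.
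One element of $S_i$ is the product of the other two, so that $2\in\mathfrak{a}_i$ by \eqref{eq:two}.
Hence $8\in2\mathfrak{a}_1\mathfrak{a}_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{eq:three} and Proposition \ref{prop:eight}, the class $\delta$ is annihilated by $3^r$ and by $8$.
Thus $\delta=0$, and $\Tor(X)=1$ by Lemma \ref{lem:order}.
\end{proof}

\begin{cor}\label{cor1}
Let $X$ be as in Theorem \ref{thm1}.
\begin{enumerate}
\item For any field extension $L/\C$, the degree map $\CH_0(X_L)\to\Z$ is an isomorphism.
\item For any field extension $L/\C$ and any $i\ge0$, $m\ge1$,
the map $H^i(L,\Z/m)\to H^i_{\mathrm{nr}}(L(X)/L,\Z/m)$ is an isomorphism.
\item Every integral Hodge class in $H^4(X,\Z)$ is algebraic.
\end{enumerate}
\end{cor}

\begin{proof}
The statement (i) is equivalent to $\Tor(X)=1$ by \cite[Lemma 1.3]{ACP},
and it implies (ii) by \cite[Theorem 2.11]{Me}.
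In particular $H^3_{\mathrm{nr}}(X,\Q/\Z)=0$.
When $\CH_0(X)=\Z$, this group is isomorphic to the group of integral Hodge classes of degree four
modulo the algebraic ones \cite[Th\'eor\`eme 1.1]{CV}, whence (iii).
\end{proof}

\begin{rmk}
Together with \cite{To} and \cite{PS}, Theorem \ref{thm1} shows that
the existence of an integral decomposition of the diagonal is not constant
in the family of smooth quartic fourfolds, nor in that of smooth quartic fivefolds.
\end{rmk}

%%%
\section{Fermat hypersurfaces}\label{s5}

In this section $X=F_d^n$.
Here the second annihilator comes from a linear subspace rather than from a second group.

\begin{proof}[Proof of Theorem \ref{thm2}]
(i)
Since $n+1\ge d$, we can let $\mu_d^d$ act on $X$,
the generator $\rho_i$ multiplying $x_i$ by $\zeta_d$ for $i=1,\dots,d$.
For a non-empty subset $I\subset\{1,\dots,d\}$, put $u=(x_i)_{i\in I}$.
The set of the remaining coordinates contains $x_0$, and so is not empty.
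Proposition \ref{prop:line} (i) gives $N_I\delta=0$,
and the assertion follows from Lemmas \ref{lem:norm} and \ref{lem:order}.

(ii)
There are $n+2\ge2(d-1)$ coordinates, and $d$ is odd.
Hence $X$ contains the linear subspace of dimension $d-2$ consisting of the points
\[
[w_1:-w_1:\cdots:w_{d-1}:-w_{d-1}:0:\cdots:0].
\]
By Proposition \ref{prop:linear}, $\Tor(X)$ divides $(d-1)!$.
Since $2d-4\ge d-1$, it also divides a power of $d$ by (i).
These two integers are coprime because $d$ is a prime.
\end{proof}

%%%
\section{Quartic threefolds}\label{s6}

Finally, let $X$ be the threefold \eqref{eq:Y}.
We know that $8\delta=0$ by Proposition \ref{prop:eight}.
For $i=1,2$, let $\rho_i$ be the automorphism which multiplies $x_i$ by $\zeta_3$,
and $\gamma_i$ the one which multiplies both $x_i$ and $y_i$ by $\zeta_4$.
The other coordinates are left fixed.

\begin{lem}\label{lem:rho}
We have $\rho_1\delta=\rho_2\delta$.
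\end{lem}

\begin{proof}
By Proposition \ref{prop:line} (ii), the elements $1+\rho+\rho^2$ with
$\rho=\rho_1,\rho_2,\rho_1\rho_2$ annihilate $\delta$.
Each character $\chi$ of $\mu_3^2$ sends each of them to $0$ or $3$.
If it sends all three to $0$, then $\chi(\rho_1)=\chi(\rho_2)$.
Decomposing the group ring as in the proof of Lemma \ref{lem:norm},
we see that the ideal they generate contains $3^r(\rho_1-\rho_2)$ for some $r$.
Since $8\delta=0$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:gamma}
We have $\gamma_i^2\delta=\delta$ for $i=1,2$.
\end{lem}

\begin{proof}
By symmetry we may take $i=1$.
Let $\e$ be the involution which changes the sign of $a_1$.
Since it preserves $h(x_1,y_1)$, Lemma \ref{lem:rho} also applies to the coordinates
$(\e^*x_1,\e^*y_1)$ in place of $(x_1,y_1)$, and gives $\e\rho_1\e\,\delta=\rho_2\delta$.
Hence $\delta$ is fixed by
\[
\theta=\rho_1^{-1}\e\rho_1\e.
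\]
This element acts on $(x_1,y_1)$ by a matrix of determinant one, and fixes the other coordinates.

Consider the action on the four zeros of $h$ in $\P^1$.
The element $\rho_1$ acts as a cycle of length three.
The element $\e$ acts as a product of two disjoint transpositions,
for a zero fixed by $\e$ would be a multiple zero by Lemma \ref{lem:even}.
Their commutator $\theta$ is again a product of two disjoint transpositions,
and so has order two in $\mathrm{PGL}_2(\C)$.
A matrix in $\mathrm{SL}_2(\C)$ with this property has square $-1$.
Therefore $\gamma_1^2=\theta^2$ fixes $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\gamma$ be one of $\gamma_1$, $\gamma_2$ and $\gamma_1\gamma_2$.
Proposition \ref{prop:line} (i) gives $(1+\gamma+\gamma^2+\gamma^3)\delta=0$.
By Lemma \ref{lem:gamma}, this reads $2(1+\gamma)\delta=0$.
Applying \eqref{eq:two} with $\sigma=\gamma_1$ and $\tau=\gamma_2$ to the class $2\delta$,
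we obtain $4\delta=0$.
\end{proof}

\begin{rmk}
The argument of section \ref{s4} breaks down for the threefold because only two cubes are available.
The characters of $\mu_3^2$ with $\chi(\rho_1)=\chi(\rho_2)\ne1$ vanish on all three norm elements,
so that the ideal these elements generate contains no non-zero integer.
We do not know whether the torsion order of \eqref{eq:Y} is $1$, $2$ or $4$.
\end{rmk}

\end{document}
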